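\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\KK}{\mathsf{K}}
\newcommand{\SL}{\mathrm{SL}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{The Sequence $\Omega(n)$ along Quadratic Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

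\begin{abstract}
Let $G$ be an irreducible quadratic polynomial with no fixed prime divisor, and let $\Omega$ count prime factors with multiplicity. We prove that for every $k\ge 1000$ there are at least $X/(\log X)^{2+o(1)}$ integers $n\le X$ with $\Omega(G(n))=k$. This passes the parity barrier for $n^2+1$, and it shows that every orbit of a minimal system stays dense when sampled along $\Omega(G(n))$. For large $k$, all of the prime factors can be taken below $X^{\epsilon}$.
\end{abstract}

\section{Introduction}

Write $\Omega(n)$ for the number of prime factors of $n$, with repetitions included. Bergelson and Richter recast the Prime Number Theorem as an ergodic theorem along this sequence.

\begin{theorem}[Theorem A in \cite{BR}]\label{thm:BR}
In a uniquely ergodic system $(\mathcal X,\mathsf T)$, the sequence $\mathsf T^{\Omega(n)}x$ equidistributes for every $x\in\mathcal X$.
\end{theorem}

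Loyd \cite{Loyd} showed that there is no analogue for almost every point of a general ergodic system, and that Theorem \ref{thm:BR} is independent of the Erd\H{o}s--Kac Theorem. Both results reflect the regularity with which $\Omega(n)$ takes each individual value. It is natural to ask what remains of this when $n$ is replaced by a polynomial $G(n)$. The pair $\Omega(n),\Omega(n+1)$ is now well understood \cite{CR,OA1,WY}, and so are certain polynomials in several variables \cite{DLMS,QZ}.

For an irreducible quadratic in one variable, even the set of values of $\Omega(G(n))$ has been unknown. Iwaniec \cite{Iw} proved that $\Omega(n^2+1)\le2$ infinitely often, and Lemke Oliver \cite{LO} treated general quadratics. The parity phenomenon prevents such sieve arguments from saying which value occurs. For many quadratics, algebraic identities show that $\Omega(G(n))$ is infinitely often even and infinitely often odd \cite{BCG,Te}, but they do not control its value. We know of no earlier result that names a single $k$ for which $\Omega(n^2+1)=k$ infinitely often. The aim of this paper is to show that every large $k$ has this property.

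\begin{theorem}\label{thm:main}
Let $G\in\Z[x]$ be an irreducible quadratic with positive leading coefficient and no fixed prime divisor. For every $k\ge1000$ and all large $X$,
\[
\#\{n\le X:\ \Omega(G(n))=k\}\ \gg_{G,k}\ \frac{X}{(\log X)^2(\log\log X)^{k}}.
\]
\end{theorem}

The expected order of magnitude is $X(\log\log X)^{k-1}/\log X$, so the bound loses essentially one logarithm. We have not tried to optimize the number $1000$. Theorem \ref{thm:main} is the case $r=1$ of a statement that also controls the sizes of the factors.

\begin{theorem}\label{thm:smooth}
Let $G$ be as above, let $r\ge1$ and let $k\ge1000r$. For large $X$, there are $\gg_{G,k,r}X(\log X)^{-2}(\log\log X)^{-k}$ integers $n\le X$ such that $G(n)$ is a product of exactly $k$ primes, each $O_G(X^{2/r})$.
\end{theorem}

In particular, for every $\epsilon>0$, the value $G(n)$ is $X^\epsilon$-smooth for $X^{1-o(1)}$ integers $n\le X$. The constructions of such values in \cite{Sch,BFMW} use polynomial substitutions and give only a small power of $X$. We also obtain a topological version of Theorem \ref{thm:BR} along all irreducible quadratics.

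\begin{corollary}\label{cor:dyn}
Let $G\in\Z[x]$ be any irreducible quadratic with positive leading coefficient, and let $(\mathcal X,\mathsf T)$ be minimal. For every $x\in\mathcal X$ and every non-empty open set $O$,
\[
\#\{n\le X:\ \mathsf T^{\Omega(G(n))}x\in O\}\ \ge\ X(\log X)^{-2-o(1)}.
\]
In particular, $\Omega(G(n))$ visits every residue class to every modulus this often.
\end{corollary}

We do not prove equidistribution along $\Omega(G(n))$, which would contain Chowla's conjecture for $G$. Our method only sees those $n$ for which $G(n)$ has a divisor very close to $n$, and these have density zero.

We describe the proof for $n^2+1$. We count factorizations $n+i=\gamma zw$ in $\Z[i]$, where $|z|\approx|w|$ and $\gamma$ is a product of a fixed number of primes of polylogarithmic size. The main estimate, Theorem \ref{thm:tri}, finds cancellation in this count with an arbitrary weight on $w$. After Cauchy--Schwarz one meets pairs $y=\gamma z$, $y'=\gamma'z'$ whose determinant $t=\det(y,y')$ is small and which satisfy $y\equiv y'\pmod t$. The key observation is that
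\[
\det(\gamma z,\gamma'z')=\det(\bar\gamma'z,\bar\gamma z').
\]
In terms of the two vectors on the right, the congruence becomes a congruence between the \emph{norms} of $\gamma$ and $\gamma'$. The large sieve then supplies cancellation.

To exploit this we use the determinant graph, introduced by OpenAI \cite{OA2} for shifted primes and refined in \cite{Li} and in the work of L\"u, Wang and Wu discussed there. It descends from the divisibility graphs of Helfgott--Radziwi\l\l{} \cite{HR} and Pilatte \cite{Pi}. From \cite{OA2} we take the padding of vectors by lists of shared primes, the use of a high moment, the averaging over a root vector, and the separation in size of the small primes. In those papers the cancellation comes from an equation expressing $t$ as a difference of two products of small primes, which has no counterpart here. The congruence above replaces it. We also replace the expansion over recurring primes by a short argument with the Hoeffding decomposition, so no result about these graphs is assumed. Small moduli are treated by the method of Matom\"aki and Radziwi\l\l{} \cite{MR}, which was adapted to narrow sectors in \cite{JT}.

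\section{Background Material}\label{sec:back}

Throughout, $X$ is large and $L=\log X$. Implied constants may depend on $G$ and on all fixed parameters. We write $e(x)=e^{2\pi ix}$.

\subsection{Quadratic orders}
Let $G(n)=c_2n^2+c_1n+c_0$ be as in Theorem \ref{thm:main}. Put
\[
\Delta=c_1^2-4c_0c_2,\qquad \theta=(c_1+\sqrt\Delta)/2,\qquad \cO=\Z+\Z\theta,\qquad \fa=\Z c_2+\Z\theta .
\]
Since $G$ is primitive, $\fa$ is an invertible ideal of $\cO$. The norm $\Nm z=z\bar z$ satisfies
\begin{equation}\label{eq:norm}
\Nm(mc_2+m'\theta)=c_2(c_2m^2+c_1mm'+c_0m'^2).
\end{equation}
Let $[x,y]=(\bar xy-x\bar y)/\sqrt\Delta$ be the determinant in the basis $1,\theta$. Then
\begin{equation}\label{eq:ident}
[\delta x,\delta y]=\Nm\delta\,[x,y],\qquad [\gamma x,\gamma'y]=[\bar\gamma'x,\bar\gamma y],\qquad [1,yw]=[\bar w,y].
\end{equation}
If $\xi\in\fa$ and $[1,\xi]=1$, then $\xi=c_2n+\theta$ for some $n\in\Z$, and $\Nm\xi=c_2G(n)$.

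Near the positive real axis of the plane $\cO\otimes\R$, write $y=\sqrt{\Nm y}\exp(\vartheta(y)\sqrt\Delta/2)$ with $\vartheta(y)$ real and small. The angle $\vartheta$ is additive under multiplication, and
\begin{equation}\label{eq:angle}
[x,y]=2\sqrt{\Nm x\,\Nm y}\ \Delta^{-1/2}\sinh\big((\vartheta(y)-\vartheta(x))\sqrt\Delta/2\big).
\end{equation}
Let $\cU(\epsilon)$ be the set of such $y$ with $|\log\Nm y|\le\epsilon$ and $|\vartheta(y)|\le\epsilon$. Fix $\epsilon_0>0$ sufficiently small in terms of $G$, and put $\cU=\cU(4\epsilon_0)$. In particular, elements of $\cU$ have norm in $[\frac12,2]$, and multiplication by one of them moves any vector by at most a tenth of its sup norm in the basis $1,\theta$. For a function $b$ supported on $\cO\cap Y\cU$, with $Y>0$, define
\[
\hat b(s,\nu)=\sum_z b(z)(\Nm z)^{is}e^{i\nu\vartheta(z)}.
\]
This transform turns the convolution $(b*b')(z)=\sum_{z_1z_2=z}b(z_1)b'(z_2)$ into a product.

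\subsection{Prime and rough elements}
Let $\fb\in\{\cO,\fa\}$, and for $z\in\fb$ put $\Nm_\fb z=\Nm z/[\cO:\fb]$. Let $\Lambda_\fb(z)=\log\Nm_\fb z$ if $z\in\fb$ and $\Nm_\fb z$ is prime, and $\Lambda_\fb(z)=0$ otherwise. Call $z\in\fb$ \emph{rough} if $\Nm_\fb z$ has no prime factor $p\le\exp(L^{1/2})$. By \eqref{eq:norm}, a rough element lies in $p\cO$ for no such $p$. A class modulo $q\fb$ is \emph{reduced} if $\Nm_\fb$ is coprime to $q$ on it. The number $\varphi_\cO(q)$ of reduced classes does not depend on $\fb$. Put
\[
V=\prod_{p\le\exp(L^{1/2})}\varphi_\cO(p)/p^2\asymp L^{-1/2}.
\]

\begin{lemma}\label{lem:pnt}
Fix $\eta,C>0$ and a smooth function $\phi$ supported in $\cU$. Let $X^\eta\le Z\le X$ and $q\le L^C$. Let $b$ be the restriction of $\Lambda_\fb(z)\phi(z/Z)$ to a reduced class modulo $q\fb$. Then for $|s|,|\nu|\le X^2$,
\[
\hat b(s,\nu)=\frac{C_\fb}{\varphi_\cO(q)}\int\phi(z/Z)(\Nm z)^{is}e^{i\nu\vartheta(z)}\,dz+O(Z^2L^{-C}),
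\]
where $C_\fb>0$ depends only on $\fb$. If $\Lambda_\fb$ is replaced by $V^{-1}$ times the indicator of the rough elements of $\fb$, the same formula holds for $|s|,|\nu|\le L^C$, with another positive constant.
\end{lemma}

\begin{proof}
The first statement is the prime number theorem for Hecke characters, in the Vinogradov--Korobov range. Membership in $\fb$ is a fixed congruence condition in the maximal order. So the weight expands into Hecke characters of $\Q(\sqrt\Delta)$ of modulus $O(q)$, with total coefficient mass $L^{O(1)}$. Apart from a negligible tail, their archimedean parameters are at most $X^3$. By Coleman's zero-free region \cite{Co}, their $L$-functions have no zeros of height at most $X^4$ and real part above $1-L^{-3/4}$, except for a possible real zero of a real character. That zero is controlled by Siegel's theorem for number fields \cite{Mi}. Hence each character contributes its pole, if it has one, and an error saving any power of $L$. The poles give the main term.

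The second statement is the fundamental lemma of the sieve \cite[Chapter 6]{IK}, applied in squares of side $ZL^{-C'}$ with $C'$ large.
\end{proof}

\subsection{Mean values in the angle}

\begin{lemma}\label{lem:mean}
Let $|b|\le1$ be supported on $\cO\cap Y\cU$, with $Y\ge2$, and let $s\in\R$.
\begin{enumerate}
\item[(i)] $\int_{-U}^U|\hat b(s,\nu)|^2d\nu\ll(U+Y^2)Y^2\log Y$.
\item[(ii)] If $\mathcal E\subset[-Y^{5/2},Y^{5/2}]$ has measure at most $Y^{1/12}$, then $\int_{\mathcal E}|\hat b(s,\nu)|^2d\nu\ll Y^4\log Y$.
\item[(iii)] Suppose that $Y^2=P=L^{C_0}$ with $C_0\ge1000$, and that $b$ is supported on elements with distinct prime norms. Then the set of $|\nu|\le X^2$ with $|\hat b(s,\nu)|>P^{0.999}$ has measure at most $X^{1/100}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:angle}, non-parallel elements of $Y\cU$ have angles $\gg Y^{-2}$ apart. A primitive $y$ has $O(Y/\sqrt{\Nm y})$ integer multiples in $Y\cU$, and the squares of these counts sum to $O(Y^2\log Y)$. So (i) follows from the mean value theorem for well-spaced frequencies.

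For (ii), let $\mathcal Z(\nu)=\sum_{z\in Y\cU}e^{i\nu\vartheta(z)}$. On a row $z=x+j\sqrt\Delta$ with $x$ fixed, we have $\vartheta=2j/x+\frac23\Delta(j/x)^3+\cdots$. The first and third derivatives in $j$ therefore have sizes $Y^{-1}$ and $Y^{-3}$. Apply the Kusmin--Landau inequality when $|\nu|/Y$ is small, and van der Corput's third derivative test \cite[Theorem 5.11]{Ti} otherwise. This gives
\[
\mathcal Z(\nu)\ll Y^2/(1+|\nu|)+Y^{23/12}\qquad(|\nu|\le2Y^{5/2}).
\]
By duality and Schur's test, the integral in (ii) is $\ll Y^2\sup_{\nu\in\mathcal E}\int_{\mathcal E}|\mathcal Z(\nu-\nu')|d\nu'\ll Y^4\log Y$.

For (iii), let $j=\lceil2L/\log P\rceil$. Distinct products of $j$ elements of the support are primitive and have distinct norms, so they are not parallel. Their angles are thus $\gg(2P)^{-j}$ apart, and $\int_{|\nu|\le X^2}|\hat b|^{2j}\ll j!\,(2P)^{2j}$. The measure in question is $\ll(4jP^{0.002})^j\le P^{0.003j}\le X^{0.007}$.
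\end{proof}

\subsection{Counting matrices}

\begin{lemma}\label{lem:sl2}
Let $I\subset[-2W,2W]$ be an interval, let $\mathcal C\subset(W,2W]\times[-2W,2W]$ be convex, and let $g_0\in\SL_2(\Z/q\Z)$. The number of $g=\left(\begin{smallmatrix}u&u^*\\v&v^*\end{smallmatrix}\right)\in\SL_2(\Z)$ with $g\equiv g_0\pmod q$, $u\in I$ and $(v,v^*)\in\mathcal C$ is
\[
\frac{|I|}{\zeta(2)\,|\SL_2(\Z/q\Z)|}\int_{\mathcal C}\frac{dv\,dv^*}{v}+O(qW^{7/4}).
\]
\end{lemma}

\begin{proof}
Fix $v\equiv v_0\pmod q$, and let $I_v$ be the slice of $\mathcal C$ above $v$. Write $v=v_1v_2$ with $v_1\mid q^\infty$ and $(v_2,q)=1$. The conditions on $(u,v^*)$ are
\[
(u,v^*)\equiv(u_0,v_0^*)\pmod q,\qquad uv^*\equiv1+vu_0^*\pmod{qv}.
\]
They allow exactly $v_1$ classes modulo $qv_1$, and they require $uv^*\equiv1\pmod{v_2}$. Apply Weil's bound for Kloosterman sums modulo $v_2$ in each class. The number of pairs in $I\times I_v$ is
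\[
\frac{|I||I_v|}{q^2v}\prod_{p\mid v,\ p\nmid q}\Big(1-\frac1p\Big)+O(v_1W^{2/3}).
\]
There are $O(qW^{1/12})$ possible values of $v_1$, so the errors sum to $O(qW^{7/4})$. Along the progression $v\equiv v_0$, the product has mean $\prod_{p\nmid q}(1-p^{-2})$, with error $O(\log W)$ in its partial sums. Since $|I_v|/v$ has bounded variation, partial summation finishes the proof.
\end{proof}

\section{A Graph on Primitive Vectors}\label{sec:graph}

\subsection{Definitions}\label{sub:def}
Fix $B\ge1$, an integer $J\ge168B+36$, and then $C_0$ sufficiently large in terms of $B$ and $J$. Put
\[
E=L^{2B},\quad M=\lfloor L^{1/3}\rfloor,\quad Q=(M+1)^{J/4},\quad P=L^{C_0},\quad R=P^{J-1},\quad T=R^3 .
\]
Then $Q\ge E^7L^3$ and $P\ge(QEL)^{100}$. Let $P_1=\dots=P_{J-1}=P$ and $P_J=R^5$, so that $P_1\cdots P_J=T^2$.

Let $\cP_1,\dots,\cP_J$ be disjoint sets of primes with $|\cP_i|\gg P_i/\log P_i$. Suppose that each $p\in\cP_i$ is the norm of a chosen element $\pi_p\in\cO\cap\sqrt{P_i}\,\cU(\epsilon_0/J)$. We call these primes \emph{marks}. Those in $\cP_J$ are \emph{large} and the others are \emph{small}. For a squarefree product $n$ of marks, put
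\[
\pi_n=\prod_{p\mid n}\pi_p,\qquad \rho(n)=\prod_{p\mid n}\frac1{p+1}.
\]
Let $\cA$ be the set of products $p_1\cdots p_J$ with $p_i\in\cP_i$. Each $a\in\cA$ satisfies $a\asymp T^2$, and the product of its small marks is $\asymp R$. A \emph{pad} is a squarefree product of exactly $M$ marks from each $\cP_i$. A \emph{list} is defined in the same way with $M+1$ in place of $M$. Each list $S$ has exactly $Q^4$ factorizations $S=Da$ with $D$ a pad and $a\in\cA$.

In this section $[\cdot,\cdot]$ is the determinant on $\Z^2$. For $x\in\Z^2$ put
\[
\fc_q(x)=\sum_{d\mid q,\ x\in d\Z^2}d\,\mu(q/d),\qquad \kappa_t(x)=\frac1{|t|}\sum_{q\mid t,\ q>Q}\fc_q(x).
\]
Thus $\fc_q(x)$ is the Ramanujan sum evaluated at the gcd of the coordinates of $x$, and
\begin{equation}\label{eq:kappa}
\kappa_t(x)=1_{x\in t\Z^2}-\frac1{|t|}\sum_{q\mid t,\ q\le Q}\fc_q(x),\qquad|\kappa_t(x)|\le1_{x\in t\Z^2}+\frac{Q^2}{|t|}.
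\end{equation}

Let $h$ be a real linear form on $\Z^2$. A \emph{vertex} is a primitive $x\in\Z^2$ with $1<h(x)\le2$. For a vertex $x$ and an integer $\tau$, at most one vertex $x'$ has $[x,x']=\tau$, because two solutions differ by a multiple of $x$. Any three vectors satisfy
\begin{equation}\label{eq:three}
h(x)[x',x'']=h(x')[x,x'']-h(x'')[x,x'].
\end{equation}
A \emph{state} is a pair $\sigma=(x,S)$ of a vertex and a list. An \emph{edge} is an ordered pair of states $\sigma=(x,Da)$, $\sigma'=(x',Da')$, with $D$ a pad and $a,a'\in\cA$, such that
\[
[x,x']=Dt,\qquad T/E\le|t|\le C_GT,\qquad(a,a')=(t,Daa')=1 .
\]
Here $t$ is an integer and $C_G$ is a constant fixed in Section \ref{sub:CS}. Given any functions $b_1,b_2,b_3$ bounded by $1$, we give this edge the weight
\[
K(\sigma,\sigma')=b_1(D,t)\,b_2(a)\,b_3(a')\,\kappa_t(a'x-ax').
\]
We put $K=0$ on all other pairs. Reversing the edges gives a weight of the same form. On an edge, $x'\equiv\lambda x\pmod t$ for a unit $\lambda=\lambda(x,x')$ modulo $t$. So for $q\mid t$ we have
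\begin{equation}\label{eq:ram}
\fc_q(a'x-ax')=\sum_{j\bmod q,\ (j,q)=1}e\big(j(a'-\lambda a)/q\big).
\end{equation}
Also, $a'x-ax'\in t\Z^2$ if and only if $a'\equiv\lambda a\pmod t$.

Finally, let $\omega=(\omega_p)$ assign a line through the origin of $(\Z/p\Z)^2$ to each mark $p$. A state $(x,S)$ is \emph{active} if $x\in\omega_p$ for all $p\mid S$. Let $\KK$ be the matrix $K$ restricted to the active states. All bounds below are uniform in $h$ and the $b_i$.

\subsection{Two estimates for the weights}

\begin{lemma}\label{lem:count}
Fix a state $\sigma$.
\begin{enumerate}
\item[(i)] $\sum_{\sigma'}|K(\sigma,\sigma')|\rho(a')\ll Q^6L$.
\item[(ii)] For every $\omega$ and every set $\cS$ of at most $L$ marks,
\[
\sum_{\sigma'}|K(\sigma,\sigma')|\sum_d\rho(a'/d)\ll L^2 ,
\]
where $d>1$ runs over the divisors of $a'$ such that $p\in\cS$ and $x'\in\omega_p$ for all $p\mid d$.
\end{enumerate}
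\end{lemma}

\begin{proof}
Suppose that $d=1$ or that $d$ is a product of small marks from distinct sets $\cP_i$. Then $d|t|\ll RT\ll T^2$. For fixed $D$ and $x'$, \eqref{eq:kappa} gives
\begin{equation}\label{eq:row}
\sum_{a':\ d\mid a'}|K(\sigma,\sigma')|\rho(a'/d)\ll Q^2/|t| .
\end{equation}
Taking $d=1$ and summing over $t$ and the $Q^4$ pads proves (i).

For (ii), first let $d$ contain only small marks, and fix $D$. The relevant $x'$ are primitive points of a lattice of index $Dd$. They lie in the symmetric convex set $|[x,x']|\le C_GDT$, $|h(x')|\le2$, whose area is $O(DT)$. If the lattice points of this set are collinear, at most two of them are primitive. Otherwise their number is bounded by a constant times the area divided by the index. Hence there are $O(T/d)$ choices of $x'$. By \eqref{eq:row}, the pair $(D,d)$ contributes $O(Q^2E/d)$. Since $\sum_d1/d\ll L/P$, the total is $O(Q^6EL/P)=O(1)$.

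Now let $d$ contain a large mark $p\in\cS$, and fix $p$. We claim that at most $M+1$ pairs $(D,x')$ occur. Suppose that $(D,x')$ and $(\tilde D,\tilde x')$ occur, and that $D$ and $\tilde D$ have the same large marks. Then $D,\tilde D\ll R\,(D,\tilde D)$, so \eqref{eq:three} gives $[x',\tilde x']\ll RT\,(D,\tilde D)$. This determinant is divisible by $(D,\tilde D)$. It is also divisible by $p$, since both vectors lie on $\omega_p$. As $p\nmid D\tilde D$ and $p\asymp R^5$, while $RT=R^4$, the determinant vanishes. Thus $x'=\tilde x'$ and $Dt=\tilde D\tilde t$. If $D\ne\tilde D$, some prime of $a$ divides $\tilde D$ and hence divides $t$, which is excluded. This proves the claim.

For each such pair, write $a'=pa''$ with $a''\ll R$. The congruence $pa''\equiv\lambda a\pmod t$ has at most one solution, since $|t|\ge R^3/E$. So the pair contributes $O(1+RQ^2E/T)=O(1)$. Summing over $p$ gives $O(LM)$.
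\end{proof}

\begin{lemma}\label{lem:ls}
For all square-summable functions $f,f'$ on the set of states,
\[
\sum_{\sigma,\sigma'}K(\sigma,\sigma')\sqrt{\rho(a)\rho(a')}\,f(\sigma)f'(\sigma')\ll Q^3L\,\|f\|\,\|f'\|.
\]
\end{lemma}

\begin{proof}
Each state contains $Q^4$ pads. By Cauchy--Schwarz, it suffices to prove the bound with $L/Q$ in place of $Q^3L$ for each fixed $D$. Regard $f$ and $f'$ as functions of $(x,a)$ and $(x',a')$, extended by zero, and absorb the bounded factors $b_2(a)T\sqrt{\rho(a)}$ and $b_3(a')T\sqrt{\rho(a')}$. We must then bound the norm of the matrix with entries $T^{-2}b_1(D,t)\kappa_t(a'x-ax')$.

We first drop the conditions $(a,a')=(t,aa')=1$. By \eqref{eq:kappa}, all absolute row and column sums remain $O(Q^2L)$. The entries with $(t,a)>1$ have row sums
\[
\ll Q^2\sum_{p\mid a}\ \sum_{p\mid t}|t|^{-1}\ll Q^2L/P.
\]
The same holds for the column sums of the entries with $(t,a')>1$. The remaining entries with $(a,a')>1$ have row sums
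\[
\ll T^{-2}\sum_{p\mid a}\sum_t\big(Q^2T^2/(p|t|)+1\big)\ll Q^2L/P.
\]
By Schur's test, dropping the conditions changes the norm by $O(Q^2LP^{-1/2})$, which is acceptable.

Put $\tilde f(x,\alpha)=\sum_af(x,a)e(\alpha a)$, and define $\tilde f'$ likewise. By \eqref{eq:ram}, the bilinear form is now at most
\[
T^{-2}\sum_{x,x'}\frac1{|t|}\sum_{q\mid t,\ q>Q}\ \sum_{(j,q)=1}|\tilde f(x,-\lambda j/q)|\,|\tilde f'(x',j/q)| .
\]
Apply Cauchy--Schwarz. The map $j\mapsto-\lambda j$ permutes the reduced classes, and each $t$ occurs at most once for a given $x$. So the sum involving $f$ is
\[
\ll\sum_x\ \sum_{Q<q\le C_GT}\frac Lq\sum_{(j,q)=1}|\tilde f(x,j/q)|^2\ll\frac LQ\,T^2\|f\|^2,
\]
by the large sieve \cite[Theorem 7.7]{IK}, since $a\ll T^2$. The sum involving $f'$ is bounded in the same way.
\end{proof}

\subsection{Random lines}
Put $\ell=\lfloor L^{1/2}\rfloor$. Let $\delta_\sigma$ be the unit vector at $\sigma$ if $\sigma$ is active, and zero otherwise.

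\begin{prop}\label{prop:random}
Let the lines $\omega_p$ be independent and uniformly distributed. There is a constant $C$ such that for every state $\sigma$,
\[
\E\,\|(\KK^*\KK)^\ell\delta_\sigma\|^2\le(CQ^3L^2)^{4\ell}.
\]
\end{prop}

\begin{proof}
A state $(x,S)$ is active with probability $\rho(S)$. Call a finitely supported family $F=(F_\sigma)$ of functions of $\omega$ \emph{simple} if it has two properties. First, $F_{(x,S)}$ does not depend on the lines $\omega_p$ with $p\mid S$. Second, each $F_\sigma$ is a sum of functions that each depend on at most $L$ lines. Put $\|F\|^2=\sum_\sigma\rho(S)\,\E|F_\sigma|^2$. This is the expected squared norm of the restriction of $F$ to the active states.

Each application of $\KK$ or $\KK^*$ brings in at most $J$ new lines per term, and $2J\ell\le L$. Hence every vector met in forming $(\KK^*\KK)^\ell\delta_\sigma$ is the restriction of a simple family. By induction, it is enough to show that for simple $F,F'$,
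\begin{equation}\label{eq:simple}
\E\sum_{\sigma,\sigma'\text{ active}}K(\sigma,\sigma')F_\sigma F'_{\sigma'}\ll Q^3L^2\|F\|\,\|F'\| .
\end{equation}

On an edge, $x$ and $x'$ span the same line modulo each $p\mid D$. So both ends are active with probability $\rho(Daa')$. Let $F_\sigma^{\sigma'}$ be $F_\sigma$ with $\omega_p$ set equal to the line of $x'$ for all $p\mid a'$. Define $F'^{\,\sigma}_{\sigma'}$ symmetrically. The left side of \eqref{eq:simple} equals
\[
\sum_{\sigma,\sigma'}K(\sigma,\sigma')\rho(Daa')\,\E\big[F_\sigma^{\sigma'}F'^{\,\sigma}_{\sigma'}\big].
\]
Suppose we erase the two superscripts. For each $\omega$, we may then apply Lemma \ref{lem:ls} to $\sqrt{\rho(S)}F_\sigma(\omega)$ and $\sqrt{\rho(S')}F'_{\sigma'}(\omega)$. The resulting sum is $O(Q^3L\|F\|\|F'\|)$. To bound the effect of erasing them, we claim that for each $\sigma$,
\begin{equation}\label{eq:infl}
\sum_{\sigma'}|K(\sigma,\sigma')|\rho(a')\,\E|F_\sigma^{\sigma'}-F_\sigma|^2\ll L^2\,\E|F_\sigma|^2 .
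\end{equation}
Grant this and its mirror image. By Cauchy--Schwarz and Lemma \ref{lem:count}(i), the effect is at most a constant times $\big((L^2\cdot Q^6L)^{1/2}+L^2\big)\|F\|\|F'\|$, and \eqref{eq:simple} follows.

To prove \eqref{eq:infl}, use the Hoeffding decomposition $F_\sigma=\sum_\cS F_\cS$. Here $F_\cS$ depends only on the lines indexed by the set of marks $\cS$, and has mean zero in each of them. The components are orthogonal, and they vanish when $|\cS|>L$.

For a given edge, group the sets $\cS$ according to the product $d$ of their elements that divide $a'$. The group $d=1$ is unchanged by the substitution. There are fewer than $2^J$ other groups, and the functions within one group remain orthogonal after the substitution. Hence
\[
\E|F_\sigma^{\sigma'}-F_\sigma|^2\ll\sum_{\cS:\ d>1}\big(\E|F_\cS^{\sigma'}|^2+\E|F_\cS|^2\big).
\]
Let $\chi(\omega)$ be the indicator that $x'\in\omega_p$ for all $p\mid d$. Then
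\[
\rho(a')\,\E|F_\cS^{\sigma'}|^2=\rho(a'/d)\,\E\big[\chi|F_\cS|^2\big],\qquad
\rho(a')\,\E|F_\cS|^2=\rho(a'/d)\,\E[\chi]\,\E|F_\cS|^2 .
\]
Multiply by $|K(\sigma,\sigma')|$ and sum over $\sigma'$ inside the expectation. By Lemma \ref{lem:count}(ii), each $\cS$ contributes $O(L^2\,\E|F_\cS|^2)$. Summing over $\cS$ gives \eqref{eq:infl}.
\end{proof}

\subsection{Fixed lines}
Averaging over the starting vertex now simulates random lines.

\begin{prop}\label{prop:graph}
Let $X^{1/3}\le W\le X$, let $h(u,v)=v/W$, and let $\omega$ be arbitrary. Let $n_0\ge W^2\exp(-L^{1/2})$. Suppose that $f$ and $f'$ are bounded by $1$, and that each is supported on at most $n_0$ active states $((u,v),S)$, all with $|u|\le2W$. Then
\[
\sum_{\sigma,\sigma'}K(\sigma,\sigma')f(\sigma)f'(\sigma')\ll Q^3L^2n_0 .
\]
\end{prop}

\begin{proof}
Let $H=\exp(O(M\log L))$ bound both $D|t|$ and the number of lists. By \eqref{eq:three}, a walk $x_0,x_1,\dots$ of at most $4\ell$ steps satisfies $[x_0,x_j]\ll\ell H$. So at most $N=\exp(O(M\log L))$ states are within $4\ell$ steps of a given one. Write $\varrho=CQ^3L^2$. We claim that
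\begin{equation}\label{eq:trace}
\sum_{\sigma:\ |u|\le2W}\|(\KK^*\KK)^\ell\delta_\sigma\|^2\ll HW^2\varrho^{4\ell}.
\end{equation}

Complete the vertex $(u,v)$ to the unique $g\in\SL_2(\Z)$ with this first column and $0\le v^*<v$. The weight $K$ is invariant under a change of oriented basis. In the basis given by $g$, the vertex becomes $(1,0)$, the form becomes $h(l,\tau)=(lv+\tau v^*)/W$, and the lines become $g^{-1}\omega_p$.

Expand the summand in \eqref{eq:trace} as a sum over closed walks of length $4\ell$ in these coordinates. All coordinates are $O(\ell H)$. So, as $g$ varies, only $\exp(O(\ell M\log L))=X^{o(1)}$ walks can occur, each with weight $X^{o(1)}$. For a given walk, the inequalities $1<h\le2$ confine $(v,v^*)$ to a convex set. Whether its states are active depends only on $g$ modulo $q$, where $q=X^{o(1)}$ is the product of the marks in the walk.

Apply Lemma \ref{lem:sl2} to each walk and each class modulo $q$. The errors total $X^{o(1)}W^{7/4}\le W^2$. For $g$ uniform in $\SL_2(\Z/q\Z)$, the lines $g^{-1}\omega_p$ with $p\mid q$ are independent and uniform. The main terms therefore add up to
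\[
\frac{4W}{\zeta(2)}\sum_S\int_W^{2W}\!\!\int_0^v\E\,\|(\KK^*\KK)^\ell\delta_{((1,0),S)}\|^2\,\frac{dv^*\,dv}{v},
\]
where $\KK$ is now formed from random lines and the form $h(l,\tau)$ above. Proposition \ref{prop:random} gives \eqref{eq:trace}.

Each row of $(\KK^*\KK)^\ell$ has at most $N$ non-zero entries. By Cauchy--Schwarz and \eqref{eq:trace}, $\|(\KK^*\KK)^\ell f'\|^2\ll NHW^2\varrho^{4\ell}$. H\"older's inequality for the spectral measure of $\KK^*\KK$ then gives
\[
\|\KK f'\|^2\le\|f'\|^{2-1/\ell}\,\|(\KK^*\KK)^\ell f'\|^{1/\ell}\ll n_0\varrho^2\,(NHW^2/n_0)^{1/2\ell}\ll n_0\varrho^2 .
\]
Since $\|f\|^2\le n_0$, the proposition follows.
\end{proof}

\section{A Trilinear Estimate}\label{sec:tri}

We keep the parameters of Section \ref{sub:def}, and put $Z=(X/2T)^{1/2}$ and $Y=TZ$. For functions $f,f'$ supported on $\cO\cap Z\cU$, define
\[
\Sigma(f,f')=\sum_{a\in\cA}\ \sum_{z,w:\ [1,\pi_azw]=1}f(z)f'(w).
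\]
This form is symmetric. Fix $0<\eta\le10^{-4}$, and write $Z=Z_1Z_2$ with $X^\eta\le Z_1\le X^{2\eta}$. Fix a smooth $\phi$ supported in $\cU(\epsilon_0)$, and let
\begin{equation}\label{eq:alpha}
\alpha(z)=L^{-1}\Lambda_\cO(z)\phi(z/Z_1).
\end{equation}
Let $\beta\ll1$ be supported on the rough elements of $\fb$ in $Z_2\cU(\epsilon_0)$. We call $\beta$ \emph{balanced} if, for every $C$, its restriction $\beta_0$ to any class modulo $q\cO$ satisfies
\[
\hat\beta_0(s,\nu)\ll_CZ_2^2L^{-C}\qquad\text{whenever }q,|s|,|\nu|\le L^C.
\]

\begin{theorem}\label{thm:tri}
If $\beta$ is balanced and $f'\ll1$, then $\Sigma(\alpha*\beta,f')\ll XL^{-B}$.
\end{theorem}

\subsection{Cauchy--Schwarz}\label{sub:CS}
Let $f=\alpha*\beta$ and $F(y)=\sum_{\pi_az=y}f(z)$. An element has only $O(1)$ divisors in the support of $\alpha$, so $f\ll1$. Since $z$ is rough, $a$ is determined by $y$. Thus $F\ll1$, and $F$ is supported in $Y\cU(3\epsilon_0)$.

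Let $\phi_0\ge0$ be smooth, supported in $[\frac14,4]$ and equal to $1$ on $[\frac12,2]$. By \eqref{eq:ident} and Cauchy--Schwarz, $|\Sigma(f,f')|^2\ll Z^2\cV$, where
\[
\cV=\sum_{w\in\cO}\phi_0(\Nm w/Z^2)\Big|\sum_{y:\ [\bar w,y]=1}F(y)\Big|^2 .
\]
Since $YZ=X/2$, it suffices to prove that $\cV\ll Y^2/E$.

In a non-zero term, $\bar w$ is almost parallel to $y$. So only $O(Z^2)$ values of $w$ occur, and each line $[\bar w,y]=1$ has $O(T)$ points in $Y\cU$. Two points of such a line satisfy $y-y'=t\bar w$, where $t=[y,y']$. We have $|t|\le C_GT$ for a constant $C_G$ depending only on $G$. Conversely, if $t=[y,y']\ne0$ and $y-y'\in t\cO$, then $\bar w=(y-y')/t$ satisfies $[\bar w,y]=[\bar w,y']=1$.

Pairs with $|t|\le2T/E$ contribute $O(Y^2/E)$. Let $\psi$ be smooth, equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. Put
\[
\Psi(y,y')=\phi_0\Big(\frac{\Nm(y-y')}{t^2Z^2}\Big)\psi(tE/T).
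\]
By \eqref{eq:kappa}, $\cV=\cV_1+\cV_2+O(Y^2/E)$, where
\[
\cV_1=\sum_{y,y'}F(y)\overline{F(y')}\,\Psi\,\kappa_t(y-y'),\qquad
\cV_2=\sum_{y,y'}F(y)\overline{F(y')}\,\frac{\Psi}{|t|}\sum_{q\mid t,\ q\le Q}\fc_q(y-y').
\]
The weight $\Psi$ depends only on $\Nm y$, $\Nm y'$ and $t$, because
\[
\Nm(y-y')=\Nm y+\Nm y'-(4\,\Nm y\,\Nm y'+\Delta t^2)^{1/2}.
\]
Whenever $0<|t|\le C_GT$, the elements $y$ and $y'$ are primitive. Indeed, a rational prime dividing either of them would divide $t$, and roughness excludes this.

\subsection{Large moduli}
We show that $\cV_1\ll Y^2/E$. Write $y=\pi_{a'}z$ and $y'=\pi_az'$.

Bound $\kappa_t$ by \eqref{eq:kappa}. For the first term there, count pairs along the lines above. For the second, note that $y$ and $t$ leave $O(1)$ choices of $y'$. This shows that the terms of $\cV_1$ have total absolute value $O(Y^2Q^2L)$. Imposing both $p\mid t$ and $\pi_p\mid y$ saves a factor $p^{-2}$ in either count. So, at a cost of $O(Y^2Q^2L/P)$, we may assume that $(t,aa')=1$. This forces $(a,a')=1$.

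As $D$ runs over the pads, the elements $\bar\pi_D$ are covered by $O(M^2)$ sets of the form $\delta_0\,\cU(\epsilon_0)$. Choose the most popular of these sets, and let $\mathcal D$ be the set of pads that it contains. The integer $taa'$ is divisible by $O(1)$ marks. So the proportion of $D\in\mathcal D$ that are not coprime to it is $O(M^3\log P/P)\ll P^{-1/2}$. At a cost of $O(Y^2Q^2LP^{-1/2})$, we may therefore insert the factor
\[
|\mathcal D|^{-1}\sum_{D\in\mathcal D}1_{(D,\,taa')=1}.
\]

Next, multiply $\Psi$ by fixed smooth cutoffs in $\log\Nm(y/Y)$ and $\log\Nm(y'/Y)$, equal to $1$ on the support of $F$. Its derivatives of order at most $3$ in these variables are $O(E^6)$, uniformly in $t$. By Fourier inversion, at the cost of a factor $O(E^6)$, we may replace $\Psi$ by $b(t)(\Nm y)^{is}(\Nm y')^{is'}$. Here $|b|\le1$, and $b$ is supported on $T/E\le|t|\le C_GT$.

We now exchange the small factors of $y$ and $y'$, and attach the pad. Put
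\[
x=\bar\pi_{Da}\,z,\qquad x'=\bar\pi_{Da'}\,z' .
\]
By \eqref{eq:ident},
\[
[x,x']=Dt,\qquad a'x-ax'=\bar\pi_{Daa'}\,(y-y').
\]
The factor $\bar\pi_{Daa'}$ is invertible modulo $t$, so $\kappa_t(y-y')=\kappa_t(a'x-ax')$. Both $x$ and $x'$ are primitive, because $z$ and $z'$ are primitive and their norms are coprime to all marks.

All these vectors lie in $\delta_0Y\cU$. By the choice of $\epsilon_0$, after turning the basis $1,\theta$ by a multiple of a right angle, their coordinates satisfy $W<v\le2W$ and $|u|\le2W$ for a common $W$. Moreover $X^{1/3}\le W\le Z\exp(O(M\log L))$. Let $\omega_p=\bar\pi_p\cO/p\cO$, so that $(x,S)$ is active exactly when $\bar\pi_S\mid x$.

Then $(x,Da)$ and $(x',Da')$ are active states joined by an edge, and this edge determines $D,a,a',z,z'$. Our sum is $|\mathcal D|^{-1}$ times a sum of the form in Proposition \ref{prop:graph}. The weights are
\[
b_1(D,t)=1_{D\in\mathcal D}\,b(t),\qquad b_2(a)=a^{is'},\qquad b_3(a')=a'^{is}.
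\]
The two functions take the values $f(z)(\Nm z)^{is}$ and $\overline{f(z)}(\Nm z)^{is'}$ at the state $(\bar\pi_Sz,S)$, provided that $|u|\le2W$.

The number of lists is at most $|\cA|Q^{-4}$ times the number of pads, hence $O(M^2|\mathcal D|T^2Q^{-4})$. So we may take $n_0\asymp M^2|\mathcal D|Y^2Q^{-4}$. Proposition \ref{prop:graph} gives
\[
\cV_1\ll E^6\cdot M^2Y^2Q^{-4}\cdot Q^3L^2+Y^2Q^2LP^{-1/2}\ll Y^2/E,
\]
since $Q\ge E^7L^3$.

\subsection{Small moduli}
We show that $\cV_2\ll Y^2/E$. The constants $C_1,C_2,C_3$ below depend only on $B$ and $J$, so $C_0$ may be taken large in terms of them.

Fix $q\le Q$, and split $F$ as follows. Restrict each of the following to a class modulo $q\cO$: the factor $\pi_p$ with $p\in\cP_1$, the product of the other marked factors, the variable of $\alpha$, and the variable of $\beta$. There are $Q^{O(1)}$ pieces. On a pair of pieces $F_1,F_2$, the factor $1_{q\mid t}\,\fc_q(y-y')$ is constant.

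By \eqref{eq:angle}, and since $Y^2/T=X/2$, the weight $\Psi/|t|$ is a smooth function of
\[
\log\Nm(y/Y),\qquad\log\Nm(y'/Y),\qquad X(\vartheta(y')-\vartheta(y)).
\]
After inserting cutoffs it has bounded support, and its derivatives of order at most $10$ are $O(T^{-1}L^{C_1})$. By Fourier inversion, the pair $F_1,F_2$ contributes
\[
\ll\frac{L^{C_1}}T\iiint\frac{|\hat F_1(s,\nu X)|\,|\hat F_2(s',\nu X)|}{(1+|s|+|s'|+|\nu|)^{10}}\,ds\,ds'\,d\nu .
\]
Lemma \ref{lem:mean}(i) gives $\int_{-U}^U|\hat F_i(s,\nu X)|^2d\nu\ll UTY^2L$ for $U\ge1$. Hence the range where $|s|+|s'|+|\nu|>L^{C_2}$ is negligible for a suitable $C_2$. It remains to prove, for each piece and a suitably large $C_3$, that
\begin{equation}\label{eq:goal}
\int_{|\nu|\le XL^{C_2}}|\hat F_1(s,\nu)|^2d\nu\ll Y^4L^{-C_3}\qquad(|s|\le L^{C_2}).
\end{equation}

Factor $\hat F_1=\hat\gamma_1\hat\gamma_2\hat\alpha_0\hat\beta_0$ according to the four variables above. Let $\mathcal E$ be the part of the range where $|\hat\gamma_1|>P^{0.999}$. Off $\mathcal E$, apply Lemma \ref{lem:mean}(i) to $\gamma_2*\alpha_0*\beta_0$. This function is bounded and supported on norms $\asymp Y^2/P$, and $XL^{C_2}\le Y^2/P$. The contribution is $O(Y^4LP^{-0.002})$, which is acceptable when $C_0$ is large.

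On $\mathcal E$ we use $\hat\gamma_1\hat\gamma_2\ll T^2$, so we need
\[
\int_{\mathcal E}|\hat\alpha_0\hat\beta_0|^2\ll Z^4L^{-C_3}.
\]
Let $U=L^{C_3+1}$. The range $|\nu|\le U$ is acceptable because $\beta$ is balanced. For $|\nu|>U$, Lemma \ref{lem:pnt} and an integration by parts in $\vartheta$ give $\hat\alpha_0\ll Z_1^2/U$. By Lemma \ref{lem:mean}(iii), $\mathcal E$ has measure at most $X^{1/100}$. As $Z_2\ge X^{0.49}$, Lemma \ref{lem:mean}(ii) applies and gives $\int_{\mathcal E}|\hat\beta_0|^2\ll Z_2^4L$. This proves \eqref{eq:goal}, and with it Theorem \ref{thm:tri}.\qed

\section{Values with a Prescribed Number of Prime Factors}

\subsection{Replacing primes by rough elements}
Fix $r\ge1$ and $k\ge1000r$. Put
\[
B=2r+3,\qquad J=k-2r-2,\qquad\eta=10^{-4}r^{-2}.
\]
Then $J\ge168B+36$, as required.

Let $\phi\ge0$ be smooth and supported in $\cU(\epsilon_0/r)$, with $\phi(1)>0$. Let $\Phi$ be the density of the image of $\prod_{j\le r}\phi(z_j)\,dz_j$ under multiplication. It is smooth and supported in $\cU(\epsilon_0)$. Fix $\epsilon_1>0$ so small that $\phi$ and $\Phi$ are positive on $\cU(4\epsilon_1)$. By Lemma \ref{lem:pnt}, applied at the scales $\sqrt{P_i}$, we can choose the marks with $\pi_p\in\sqrt{P_i}\,\cU(\epsilon_1/J)$. Note that
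\[
|\cA|\gg T^2(\log L)^{-J}.
\]

A \emph{choice of scales} consists of powers of two $Z_1\in[X^\eta,X^{2\eta}]$ and $U_1,\dots,U_{r-1}\in[X^{1/2r-\eta},X^{1/2r}]$. We define $Z_2=Z/Z_1$, and then $U_r$ by $U_1\cdots U_r=Z_2$. Thus $X^{1/4r}\le U_j\le X^{0.51/r}$ for all $j$. There are $\gg L^r$ choices of scales. Given one, and $\fb\in\{\cO,\fa\}$, define $\alpha$ by \eqref{eq:alpha} and put
\begin{align*}
\beta&=\big(\Lambda_\fb\,\phi(\cdot/U_1)\big)*\big(\Lambda_\cO\,\phi(\cdot/U_2)\big)*\cdots*\big(\Lambda_\cO\,\phi(\cdot/U_r)\big),\\
\beta^\sharp(z)&=cV^{-1}\Phi(z/Z_2)\,1_{z\in\fb\text{ rough}}.
\end{align*}
Both functions are $O(L^r)$ and are supported on rough elements of $\fb$. Split the variables of $\beta$ into reduced classes and apply Lemma \ref{lem:pnt} to each. For the right constant $c>0$, the restrictions of $\beta$ and $\beta^\sharp$ to any class modulo $q\fb$ have transforms with the same main term. Hence $L^{-r}(\beta-\beta^\sharp)$ is balanced.

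Take two choices of scales. Form $\alpha,\beta,\beta^\sharp$ from the first with $\fb=\cO$, and $\alpha',\beta',\beta'^\sharp$ from the second with $\fb=\fa$. Applying Theorem \ref{thm:tri} once in each variable gives
\begin{equation}\label{eq:replace}
\Sigma(\alpha*\beta,\alpha'*\beta')=\Sigma(\alpha*\beta^\sharp,\alpha'*\beta'^\sharp)+O(XL^{-3}).
\end{equation}

\subsection{The count for rough elements}

\begin{lemma}\label{lem:main}
We have $\Sigma(\alpha*\beta^\sharp,\alpha'*\beta'^\sharp)\gg XL^{-2}(\log L)^{-J}$.
\end{lemma}

\begin{proof}
All terms are non-negative. Keep only those in which the variables of $\alpha$ and $\alpha'$ satisfy $z_1\in Z_1\cU(\epsilon_1)$ and $w_1\in Z_1'\cU(\epsilon_1)$ and have distinct norms. There are $\gg|\cA|(Z_1Z_1')^2L^{-2}$ triples $(a,z_1,w_1)$ of this kind, each of weight $\gg1$. Fix one, and put $\xi=\pi_az_1w_1$ and $m=\Nm\xi$. The integer $m$ is squarefree, and $m\asymp(TZ_1Z_1')^2\le X^{9\eta}$. It suffices to find $\gg V^2X/m$ pairs of rough elements
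\[
z\in\cO\cap Z_2\cU(4\epsilon_1),\qquad w\in\fa\cap Z_2'\cU(4\epsilon_1),\qquad\text{with }[1,\xi zw]=1 .
\]

Put $y=\xi z$ and $Y_1=TZ_1Z_1'Z_2$. By \eqref{eq:ident}, the equation says that the matrix $g$ with columns $y$ and $-\bar w$ lies in $\SL_2(\Z)$. We use the basis $-\theta,1$. Restrict $y$ to a square centered at $Y_1$ whose side is a small constant multiple of $Y_1$. Restrict the second coordinate of $\bar w$ to a similarly short interval centered at $Z_2'$. Since $\bar w$ is almost parallel to $y$, the size conditions on $z$ and $w$ then hold.

We have $Y_1Z_2'\asymp X$ and $Z_2'\le Y_1\le X^{1/2+3\eta}$. By Lemma \ref{lem:sl2}, the number of such $g$ in any class modulo $q$ is
\[
X_0/|\SL_2(\Z/q\Z)|+O(qY_1^{7/4}),
\]
where $X_0\asymp X$ does not depend on $q$.

Now impose the conditions $\xi\mid y$ and $w\in\fa$. The first has density $\prod_{p\mid m}(p+1)^{-1}\gg1/m$, and the second has a fixed positive density. We then sieve out the events $p\mid\Nm y\,\Nm w/(mc_2)$ for $p\le\exp(L^{1/2})$. By the Chinese remainder theorem, these events are independent in the limiting distribution. Let $\varpi(p)$ be their conditional densities.

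For $p\nmid2c_2\Delta$, the norm vanishes modulo $p$ on exactly $1+(\frac\Delta p)$ lines, so $\varpi(p)\le2(1+(\frac\Delta p))/p$. For $p\mid m$ one checks directly that $\varpi(p)\le2/p$. For each fixed small $p$ we have $\varpi(p)<1$. Indeed, choose $n$ with $p\nmid G(n)$; then $y=1$, $w=c_2n+\theta$ is a local solution that avoids the event. Hence $\prod_p(1-\varpi(p))\gg V^2$.

Apply the fundamental lemma with level $X^\eta$. The main term is $\gg V^2X/m\gg X^{0.99}$, and the remainder is
\[
\ll\sum_{d\le X^\eta}(c_2md)^4\,Y_1^{7/4}\ll X^{0.9}.
\]
This gives the required number of pairs. Summing over the triples, we obtain the lower bound $X|\cA|T^{-2}L^{-2}$, and the lemma follows.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:smooth}]
By \eqref{eq:replace} and Lemma \ref{lem:main},
\[
\Sigma(\alpha*\beta,\alpha'*\beta')\gg XL^{-2}(\log L)^{-J}.
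\]
Each term of this sum has weight $O(L^{2r})$. It corresponds to an element of $\fa$ whose $\theta$-coordinate is $1$, and so to a factorization
\[
c_2n+\theta=\pi_a\,z_1z_2\cdots z_{r+1}\,w_1w_2\cdots w_{r+1}.
\]
The right side lies in $\frac X2\,\cU(5\epsilon_0)$, so $1\le n\le X$. Taking norms and dividing by $c_2$ expresses $G(n)$ as a product of exactly $J+2r+2=k$ primes, each $O(X^{2/r})$.

Sum over the $\gg L^{2r}$ pairs of choices of scales. We obtain $\gg XL^{-2}(\log L)^{-J}$ factorizations in all. A given $n$ arises only $O(1)$ times. Indeed, the $k$ prime factors of $G(n)$ can be assigned to the variables in $O(1)$ ways. Each norm then leaves $O(1)$ elements near the positive real axis, and these determine the scales up to $O(1)$ choices. This proves Theorem \ref{thm:smooth}, and the case $r=1$ is Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dyn}]
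Let $d$ be the greatest common divisor of the values of $G$. By the Chinese remainder theorem, there is an $n_1$ such that $G(n_1)/d$ is coprime to $d$. Then $G(n_1+d^2n)/d$ is an irreducible integer polynomial with no fixed prime divisor. By minimality, there is a $k\ge1000$ with $\mathsf T^{k+\Omega(d)}x\in O$. Apply Theorem \ref{thm:main} to the new polynomial with this $k$. The last assertion is the case of a rotation on finitely many points.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BR} V. Bergelson and F. K. Richter, \emph{Dynamical generalizations of the prime number theorem and disjointness of additive and multiplicative semigroup actions}, Duke Math. J. 171 (2022), 3133--3200.

\bibitem{BFMW} J. Bober, D. Fretwell, G. Martin and T. D. Wooley, \emph{Smooth values of polynomials}, J. Aust. Math. Soc. 108 (2020).

\bibitem{BCG} P. Borwein, S. Choi and H. Ganguli, \emph{Sign changes of the Liouville function on quadratics}, Canad. Math. Bull. 56 (2013).

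\bibitem{CR} D. Charamaras and F. K. Richter, \emph{Asymptotic independence of $\Omega(n)$ and $\Omega(n+1)$ along logarithmic averages}, arXiv:2412.17583.

\bibitem{Co} M. D. Coleman, \emph{A zero-free region for the Hecke $L$-functions}, Mathematika 37 (1990), 287--304.

\bibitem{DLMS} S. Donoso, A. N. Le, J. Moreira and W. Sun, \emph{Averages of completely multiplicative functions over the Gaussian integers---a dynamical approach}, Trans. Amer. Math. Soc. 377 (2024), 7081--7115.

\bibitem{HR} H. A. Helfgott and M. Radziwi\l\l, \emph{Expansion, divisibility and parity}, arXiv:2103.06853.

\bibitem{Iw} H. Iwaniec, \emph{Almost-primes represented by quadratic polynomials}, Invent. Math. 47 (1978), 171--188.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, American Mathematical Society, 2004.

\bibitem{JT} O. J\"arviniemi and J. Ter\"av\"ainen, \emph{Gaussian almost primes in almost all narrow sectors}, Rev. Mat. Iberoam. 40 (2024).

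\bibitem{LO} R. J. Lemke Oliver, \emph{Almost-primes represented by quadratic polynomials}, Acta Arith. 151 (2012), 241--261.

\bibitem{Li} J. D. Lichtman, \emph{Improved bounds for the binary Chowla conjecture}, arXiv:2611.28392.

\bibitem{Loyd} K. Loyd, \emph{A dynamical approach to the asymptotic behavior of the sequence $\Omega(n)$}, Ergodic Theory Dynam. Systems 43 (2023).

\bibitem{MR} K. Matom\"aki and M. Radziwi\l\l, \emph{Multiplicative functions in short intervals}, Ann. of Math. 183 (2016), 1015--1056.

\bibitem{Mi} T. Mitsui, \emph{Generalized prime number theorem}, Jpn. J. Math. 26 (1956), 1--42.

\bibitem{OA1} OpenAI, \emph{Ordinary two-point correlations of multiplicative functions}, preprint (2026), github.com/openai/math.

\bibitem{OA2} OpenAI, \emph{The Poisson--Dirichlet law for prime predecessors}, preprint (2026), github.com/openai/math.

\bibitem{Pi} C. Pilatte, \emph{Improved bounds for the two-point logarithmic Chowla conjecture}, arXiv:2310.19357.

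\bibitem{QZ} Z. Qi and C. Zheng, \emph{A criterion for equidistribution along the $\Omega$ function over polynomial sequences with applications}, arXiv:2607.25454.

\bibitem{Sch} A. Schinzel, \emph{On two theorems of Gelfond and some of their applications}, Acta Arith. 13 (1967), 177--236.

\bibitem{Te} J. Ter\"av\"ainen, \emph{On the Liouville function at polynomial arguments}, Amer. J. Math. 146 (2024).

\bibitem{Ti} E. C. Titchmarsh, \emph{The Theory of the Riemann Zeta-Function}, 2nd ed., Oxford University Press, 1986.

\bibitem{WY} B. Wang and S. Yi, \emph{Dynamical generalizations of the two-point Chowla conjecture}, arXiv:2610.16394.

\end{thebibliography}

\end{document}
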